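\documentclass[10pt,a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lim}{Lim}

\begin{document}
\title{Leray solutions to the three-dimensional Navier--Stokes--Maxwell system with arbitrarily weak hyperviscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We construct global Leray solutions of the three-dimensional Navier--Stokes--Maxwell system with dissipation $(-\Delta)^\alpha$, for every $\alpha>1$ and all data of finite energy. Earlier results for general large data required $\alpha\ge 3/2$. The main step is a weak stability theorem for the Lorentz force. Its proof uses spectral multipliers that commute with the Maxwell operator and a rescaling transformation along light rays. The condition $\alpha>1$ in this theorem is sharp: stability fails for the Newtonian system with external forces. Existence for $\alpha=1$ remains open.
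\end{abstract}

\section{Introduction}
The subject of this article is the incompressible Navier--Stokes--Maxwell system
\begin{equation}\label{NSM}
\begin{cases}
\partial_tu+u\cdot\nabla u+Au+\nabla p=j\times B+g,&\Div u=0,\\
\partial_tF=MF-(j,0),\qquad j=E+u\times B,&\Div B=0,\\
(u,F)(0)=(u_0,F_0)
\end{cases}
\end{equation}
on $\R^3$. The unknowns are the velocity $u$, the pressure $p$ and the electromagnetic field $F=(E,B)$. The force $g$ is given and may be zero. The Maxwell operator and the viscous operator are
\[
M\binom EB=\binom{\curl B}{-\curl E},\qquad A=-\nu_0\Delta+\nu(-\Delta)^\alpha,\qquad \nu_0\ge0,\ \nu>0.
\]

The system describes a viscous conducting fluid in which the displacement current is not neglected. The speed of light and the conductivity have been scaled to one, which only changes the viscosities. For the kinetic origin of the model we refer to \cite{AS}. Smooth solutions satisfy
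\begin{equation}\label{energy}
\tfrac12\|(u,F)(t)\|_{L^2}^2+\int_0^t\|A^{1/2}u\|_{L^2}^2+\|j\|_{L^2}^2\,ds=\tfrac12\|(u_0,F_0)\|_{L^2}^2+\int_0^t\langle g,u\rangle\,ds .
\end{equation}
Whether this identity leads to global weak solutions in the sense of Leray is a central question about the model, see \cite{GIM,AG,KLN,HIS}. The obstacle is the Lorentz force $j\times B$. Both factors are only bounded in $L^2$, Maxwell's equations do not smooth, and compensated compactness does not identify the product \cite{AIM}.

For $\alpha=1$, Masmoudi \cite{Mas} solved the planar problem with $F_0\in H^s$, $s>0$. In three dimensions there are global solutions for small data \cite{IK,GIM,HIS}, for fields that are small in $\dot H^s$ with $\frac12\le s<\frac32$ \cite{AG}, and for regular axisymmetric data and a large speed of light \cite{AHH}. General large data have been treated only with much stronger dissipation. Kang, Lee and Nguyen \cite{KLN} proved global well-posedness for $\alpha\ge\frac32$ and $F_0\in H^s$, $s>0$. The exponent $\frac32$ is the borderline for the embedding $H^\alpha\hookrightarrow L^\infty$. Yu \cite{Yu} recently showed on the torus that it is the exact threshold when the velocity is prescribed: the Lorentz force is weakly stable under a bound for $u$ in $L^2_tH^\alpha_x$ if $\alpha>\frac32$, but not if $\alpha=\frac32$.

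We show that the threshold for the coupled system is $\alpha=1$. For every $\alpha>1$, all $u_0,F_0\in L^2$ with $\Div u_0=\Div B_0=0$ and all $g\in L^2_{\rm loc}([0,\infty);H^{-\alpha})$, we obtain a global weak solution with
\[
u\in L^\infty(0,T;L^2)\cap L^2(0,T;H^\alpha),\qquad F\in C([0,T];L^2),\qquad j\in L^2(0,T;L^2)
\]
for all $T$, which satisfies the energy inequality (Theorem \ref{thm:ex}). No smallness or symmetry is needed. The reason is that, for $1<\alpha\le\frac32$, limits of regular solutions with strongly convergent data and forces are again solutions (Theorem \ref{thm:stab}). For $\alpha=1$ this statement is false (Theorem \ref{thm:counter}).

Parts of the method resemble two devices that L.~Hornung \cite{Ho} combined for a semilinear stochastic Maxwell equation. The first, which he adapted from \cite{BHW}, is to apply smooth spectral multipliers that commute with $M$. This gives energy identities for fields outside the domain of $M$. The second, taken from \cite{BR}, is to remove a multiplicative term by an exponential rescaling. Exponential weights were also used by Joly, M\'etivier and Rauch \cite{JMR} to propagate compactness for ferromagnetic media.

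In \eqref{NSM}, a high frequency wave travelling in the direction $\omega$ gains energy at the rate $u\cdot\omega-1$. The rescaling must therefore depend on the light ray. In section 3 we introduce multipliers $\Pi_a$ that commute with $M$ and select the direction of propagation. In section 4 their energy identities give the equation
\[
\partial_tm+\omega\cdot\nabla m=-2hm,\qquad m|_{t=0}=0,
\]
for the energy $m$ that an approximating sequence loses to infinite frequency. The rescaling by $\exp(2\int h)$ shows that $m$ vanishes on every ray along which $h$ is integrable.

In section 5 the fluid equation is used twice. A local energy inequality, applied separately to each direction, bounds $h$ by the limit velocity. The momentum balance shows that $m$ cannot live on a set of rays of capacity zero, while the velocity is integrable along almost every ray of any thicker set. Hence $m=0$. In section 6 we construct the counterexample from Besicovitch-type families of rays, and in section 7 we discuss the scope of the results.

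\section{Preliminaries}
We fix $T>0$ and put $Q=(0,T)\times\R^3$. The norm of $L^p(\R^3)$ is $\|\cdot\|_p$ and that of $L^2(Q)$ is $\|\cdot\|_Q$. We abbreviate $L^2(0,T;H^s)$ to $L^2H^s$. Further, $\Lambda=(-\Delta)^{1/2}$ and $\PP$ is the Helmholtz projection. We fix a smooth function $\theta:[0,\infty]\to[0,1]$ with $\theta=1$ on $[0,1]$ and $\theta=0$ on $[2,\infty]$, and set $S_r=\theta(r\Lambda)$. Unless stated otherwise,
\[
1<\alpha\le\tfrac32,\qquad \eps=\tfrac{\alpha-1}2\in(0,\tfrac14],\qquad d=3-2\alpha=1-4\eps\in[0,1).
\]

\subsection{Potentials and trace inequalities}
For $0<R\le1$ and $K\in\mathbb N$ let
\[
\phi_R(x)=\Big(1+\frac{|x|^2}{R^2}\Big)^{-2},\qquad \Gamma_K=\sum_{k=0}^K2^{kd}\phi_{2^{-k}},\qquad \kappa(s)=1+\int_{\min(s,1)}^1\frac{d\tau}{\tau^{1+d}},
\]
and $\Gamma=\sup_K\Gamma_K$. Direct computation gives
\begin{equation}\label{kappa}
\Gamma(x)\le C\kappa(|x|),\quad \kappa(s\tau)\le\kappa(s)\kappa(\tau),\quad \int_0^1\kappa<\infty,\quad \kappa(R^{1+\eps})\le CR^{-d-\eps}.
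\end{equation}
If $\varrho$ is a positive measure and $I$ is a cube of side $R$, then the values of $\phi_R*\varrho$ on $I$ are comparable to each other and at least $c\varrho(I)$. The next Lemma is standard potential theory, compare \cite{AH}.

\begin{Lemma}\label{lem:trace}
Let $\varrho$ be a finite positive measure on $\R^3$ and let $Z$ be a Borel set.
\begin{itemize}
\item[a)] If $\Gamma_K*\varrho\le L$ on $Z$, then $\int_Z|S_{2^{-K}}v|^2d\varrho\le CL\|v\|_{H^\alpha}^2$.
\item[b)] If $\phi_R*\varrho\le\lambda$ on $Z$ and $r'\le r\le R$, then $\int_Z|(S_{r'}-S_r)v|^2d\varrho\le C\lambda\kappa(r')\|v\|_{H^\alpha}^2$.
\item[c)] For $v\in C_c^\infty$ we have $\int|v|\,d\varrho\le C\|v\|_{H^\alpha}\big(\int\Gamma*\varrho\,d\varrho\big)^{1/2}$.
\end{itemize}
\end{Lemma}
\begin{proof}
Consider $(1-\Delta)^{-\alpha}$ multiplied by $S_{2^{-K}}^2$, by $(S_{r'}-S_r)^2$ or by $1$. The dyadic piece at frequency $2^k$ has a kernel bounded by $C2^{kd}\phi_{2^{-k}}$. So the three kernels are bounded by $C\Gamma_K$, $C\kappa(r')\phi_R$ and $C\Gamma$. Now a) and b) follow from the $TT^*$ argument and Schur's test on $L^2(Z,\varrho)$. For c), the third bound gives $\|\vartheta\varrho\|_{H^{-\alpha}}^2\le C\int\Gamma*\varrho\,d\varrho$ whenever $|\vartheta|\le1$.
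\end{proof}

\subsection{Localization of solenoidal fields}
We call $\zeta:\R^3\to[0,1]$ a \emph{cut-off at scale $R$} if $|\nabla^i\zeta|\le c_iR^{-i}$ for all $i$. Constants may depend on the $c_i$.

\begin{Lemma}\label{lem:loc}
Let $0<r\le R\le1$, let $\zeta$ be a cut-off at scale $R$, and let $v\in H^2$ with $\Div v=0$. Put $w=(1-S_r)v$ and $q=\zeta w-\PP(1-S_r)(\zeta w)$.
\begin{itemize}
\item[a)] $\|[\Lambda^\beta,\zeta]w\|_2\le CR^{-1}\|\Lambda^{\beta-1}w\|_2$ for $1\le\beta\le2$.
\item[b)] If $\phi_R*\varrho\le\lambda$ on $\supp\zeta$, then $\int|q|^2d\varrho\le C\lambda r^{-1}\|\nabla w\|_2^2$.
\item[c)] $\big|\int(v\cdot\nabla v)\cdot(\zeta w-q)\,dx\big|\le Cr^{-1/2}\|w\|_2\|\nabla v\|_2^2$.
\end{itemize}
\end{Lemma}
\begin{proof}
For a) we scale to $R=1$. Up to a bounded operator, $\Lambda^\beta$ is pseudodifferential of order $\beta$. Hence the commutator maps $H^{\beta-1}$ to $L^2$, and $\widehat w$ vanishes on the unit ball.

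Since $\Div w=0$, we have $q=S_r(\zeta w)+(1-S_r)\nabla\Delta^{-1}(\nabla\zeta\cdot w)$. The operator $(1-S_1)\nabla\Delta^{-1}$ has a smooth symbol of order $-1$. Therefore
\begin{equation}\label{q}
|q|\le Cr^{-3}k(\cdot/r)*(\ind_{\supp\zeta}|w|),\qquad k(x)=|x|^{-2}(1+|x|^2)^{-1}.
\end{equation}
Let $I$ run through the cubes of a grid of side $r$ that meet $\supp\zeta$. Choose $x_I\in I\cap\supp\zeta$ and put $w_I=(r^{-3}\int_I|w|^4)^{1/4}$. As $k\in L^{4/3}$, we get $|q|\le C\sum_I\phi_r(\cdot-x_I)w_I$, and hence $|q|^2\le C\sum_I\phi_r(\cdot-x_I)w_I^2$. Since $\phi_r\le\phi_R$, Sobolev's inequality on each cube gives
\[
\int|q|^2d\varrho\le C\lambda\sum_Iw_I^2\le C\lambda r^{-3}\big(\|w\|_2^2+r^2\|\nabla w\|_2^2\big)\le C\lambda r^{-1}\|\nabla w\|_2^2 .
\]

The integral in c) equals $\int-\frac12|w|^2v\cdot\nabla\zeta+\zeta(v\cdot\nabla S_rv)\cdot w-(v\cdot\nabla v)\cdot q\,dx$. Its modulus is at most
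\[
C\|v\|_6\big(r^{-1}\|w\|_3\|w\|_2+\|\nabla S_rv\|_3\|w\|_2+\|\nabla v\|_2\|q\|_3\big).
\]
We insert $\|v\|_6\le C\|\nabla v\|_2$, $\|w\|_3\le Cr^{1/2}\|\nabla v\|_2$, $\|\nabla S_rv\|_3\le Cr^{-1/2}\|\nabla v\|_2$ and $\|q\|_3\le Cr^{-1/2}\|w\|_2$. The last bound follows from \eqref{q} and $k\in L^{6/5}$.
\end{proof}

\subsection{Measures that act on solenoidal fields}
A measure in $H^{-\alpha}$ does not charge sets of capacity zero. Because of the pressure, we need a version that uses only solenoidal test fields. Points of $\R^4$ are written $z=(t,x)$.

\begin{Lemma}\label{lem:sol}
Let $\mathfrak m$ be a finite $\R^3$-valued measure on $\R^4$ such that $|\int X\cdot d\mathfrak m|\le C\|X\|_{H^\alpha(\R^4)}$ for all $X\in C_c^\infty$ with $\Div_xX=0$. Then $|\mathfrak m|$ is carried by countably many Borel sets $Z$ with
\[
\int_Z\int_Z|z-z'|^{-1-d}\,d|\mathfrak m|(z)\,d|\mathfrak m|(z')<\infty .
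\]
\end{Lemma}
\begin{proof}
Put $s=1+d=4-2\alpha<2$ and write $\mathfrak m=\vartheta|\mathfrak m|$. By the Besicovitch differentiation theorem, $|\mathfrak m|$ is carried by countably many bounded Borel sets $Z$, for each of which there are $e\in\Sp$ and $\rho_0>0$ with
\begin{equation}\label{leb}
\int_{B(z,\rho)}|\vartheta-e|\,d|\mathfrak m|\le\tfrac{2-s}8|\mathfrak m|(B(z,\rho))\qquad(z\in Z,\ \rho\le\rho_0).
\end{equation}
Let $\sigma=\ind_Z|\mathfrak m|$. For $0<\delta<1$ define
\[
k(z)=\int_\delta^1\tau^{-s}e^{-|z|^2/\tau^2}\frac{d\tau}\tau,\qquad \mathcal K=\curl_x(k\,e\times x),\qquad X=\mathcal K*\sigma,\qquad I_\delta=\int k*\sigma\,d\sigma .
\]
The field $X$ is the curl of a Schwartz field, so the hypothesis applies to it. The constants below do not depend on $\delta$.

Integration by parts in $\tau$ gives $0\ge z\cdot\nabla k\ge-sk-1$. The kernel $\mathcal K=2ke+\nabla_xk\times(e\times x)$ is even, and
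\[
e\cdot\mathcal K\ge2k+z\cdot\nabla k\ge(2-s)k-1,\qquad|\mathcal K|\le4k+1.
\]
Since $k$ is radially decreasing, \eqref{leb} yields $k*(|\vartheta-e||\mathfrak m|)\le\frac{2-s}8k*|\mathfrak m|+C$ on $Z$. Consequently
\[
\int X\cdot d\mathfrak m\ge\int\big(\tfrac{2-s}2\,k*|\mathfrak m|-C\big)\,d\sigma\ge\tfrac{2-s}2I_\delta-C.
\]
On the Fourier side, $\widehat k(\xi)=c\int_\delta^1\tau^{2\alpha}e^{-\tau^2|\xi|^2/4}\frac{d\tau}\tau$ and $|\widehat{\mathcal K}|\le C|\xi||\nabla\widehat k|$. By Cauchy--Schwarz,
\[
|\widehat{\mathcal K}(\xi)|^2\le C\widehat k(\xi)\int_0^1\tau^{2\alpha}(\tau|\xi|)^4e^{-\tau^2|\xi|^2/4}\frac{d\tau}\tau\le C\widehat k(\xi)(1+|\xi|)^{-2\alpha}.
\]
Thus $\|X\|_{H^\alpha}^2\le CI_\delta$, and so $I_\delta\le C+C\sqrt{I_\delta}$. The claim follows as $\delta\to0$.
\end{proof}

\section{The Maxwell operator and its spectral multipliers}
We write $M=-\sum_i\Sigma_i\partial_i$, where the symmetric matrices $\Sigma_i$ satisfy $\Sigma_iF\cdot F=2(E\times B)_i$. For $\omega\in\Sp$ let $P_\omega$ be the orthogonal projection onto $\{(E,\omega\times E):E\cdot\omega=0\}$. Vector algebra gives
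\begin{equation}\label{alg}
\sum_i\omega_i\Sigma_i=P_\omega-P_{-\omega},\qquad P_\omega P_{-\omega}=P_\omega\Sigma_iP_{-\omega}=0,\qquad P_\omega\Sigma_iP_\omega=\omega_iP_\omega .
\end{equation}
For real $a\in C^\infty(\Sp)$ let $\Pi_a$ be the Fourier multiplier with symbol
\[
a(\hat\xi)P_{\hat\xi}+a(-\hat\xi)P_{-\hat\xi},\qquad\hat\xi=\xi/|\xi|.
\]
On the ranges of $P_{\hat\xi}$, $P_{-\hat\xi}$ and $I-P_{\hat\xi}-P_{-\hat\xi}$, the group $e^{tM}$ acts as $e^{-it\tau(\xi)}$ with $\tau=|\xi|$, $-|\xi|$ and $0$. We call these the three \emph{branches}. On the first two, $\Pi_a$ is the function $a$ of the group velocity $\nabla\tau$.

\begin{Proposition}\label{prop:mult}
The operators $\Pi_a$ preserve real fields and have the following properties.
\begin{itemize}
\item[i)] They are self-adjoint on $L^2$ and commute with $M$. Moreover $\Pi_a\Pi_b=\Pi_{ab}$ and $\Pi_1(E,B)=(\PP E,\PP B)$.
\item[ii)] $\Pi_a\Sigma_i\Pi_a=\Pi_{\omega_ia^2}$.
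\item[iii)] With the notation $\Pi_aF=(E^a,B^a)$, we have $j\cdot E^a=\sum_i(j\times B^{\omega_ia})_i$ for all $j\in\R^3$.
\item[iv)] $[\Pi_a,\varphi]$ is compact on $L^2$ for scalar $\varphi\in C_0(\R^3)$.
\end{itemize}
\end{Proposition}
\begin{proof}
Parts i) and ii) follow from \eqref{alg}. Part iii) holds because $E=-\omega\times B$ on the range of $P_\omega$. Part iv) is Tartar's commutation lemma \cite{Ta}, which is valid for every symbol that is homogeneous of degree zero and continuous on $\Sp$.
\end{proof}

\begin{Lemma}\label{lem:poy}
Let $G\in C([0,T];L^2)$ solve $\partial_tG=MG+J$ with $J\in L^2(Q)$. Then
\begin{equation}\label{poy}
\partial_t|G|^2+\sum_i\partial_i(\Sigma_iG\cdot G)=2J\cdot G.
\end{equation}
Suppose that $\phi=\phi_R$ and $\lambda\ge R$, or that $\phi=\Gamma_K$, $R=2^{-K}$ and $\lambda\ge1$. Then $\zeta=\theta(\lambda^{-1}\phi*|G|^2)$ is a cut-off at scale $R$ for each $t$, and $|\partial_t\zeta|\le C(R^{-1}+R^{-1/2}\|J(t)\|_2)$.
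\end{Lemma}
\begin{proof}
As in \cite[section 4]{Ho}, we apply $S_r$, which commutes with $M$. The identity holds for $S_rG$, and we let $r\to0$. In both cases $|\nabla^i\phi|\le C_iR^{-i}\phi$ and $\phi\le2\lambda/R$. So $D=\phi*|G|^2$ satisfies $|\nabla^iD|\le C_iR^{-i}D$ and, by \eqref{poy},
\[
|\partial_tD|\le CR^{-1}D+C(\lambda D/R)^{1/2}\|J\|_2.
\]
The derivatives of $\zeta$ vanish unless $\lambda\le D\le2\lambda$.
\end{proof}

We call $a,\tilde a\in C^\infty(\Sp;[0,1])$ a \emph{cap pair} if there are $e\in\Sp$ and $0<c_2<c_1<1$ such that $\supp a\subset\{\omega\cdot e\ge c_1\}$ and $\tilde a=1$ on $\{\omega\cdot e\ge c_2\}$. Part a) of the next Lemma is a bilinear transversality estimate of a familiar kind, compare \cite{PV} for the Schr\"odinger equation.

\begin{Lemma}\label{lem:bil}
Let $a,\tilde a$ be a cap pair. Let $\partial_tV_n=MV_n+J_n$, with $V_n(0)$ bounded in $L^2$ and $J_n$ bounded in $L^2(Q)$. Put $G=\Pi_aV_n$ and $G'=(I-\Pi_{\tilde a})V_n$.
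\begin{itemize}
\item[a)] $\int_Q(\phi_R*|G|^2)\,|G'|^2\le CR$, uniformly in $n$ and $R$.
\item[b)] If $V_n(t)\rightharpoonup0$ for every $t$, then $\int_Q\Psi G'\cdot G\to0$ for every matrix field $\Psi\in C_c(Q)$.
\end{itemize}
\end{Lemma}
\begin{proof}
We may take $e=e_1$. Write $x=(s,x')$. Since $\phi_R(x)\le(1+s^2/R^2)^{-2}$, for a) it suffices to bound
\begin{equation}\label{bil}
\big\|\,|G(t,s+s_0,x')|\,|G'(t,s,y')|\,\big\|_{L^2(dt\,ds\,dx'dy')}
\end{equation}
uniformly in $s_0$. By Duhamel's formula, Minkowski's inequality and a translation, we may assume that $s_0=0$ and that $G,G'$ are free waves on single branches $\tau,\tau'$. We take the Fourier transform in $x',y'$ and fix $\xi',\eta'\ne0$. The remaining frequencies $\xi_1,\eta_1$ lie in intervals on which $\partial_1\tau\ge c_1$ and $\partial_1\tau'\le c_2$. On the product of these intervals the map
\[
(\xi_1,\eta_1)\mapsto(\xi_1+\eta_1,\tau(\xi)+\tau'(\eta))
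\]
is injective, because its second component is strictly monotone on the level lines of the first. Its Jacobian has modulus at least $c_1-c_2$. Plancherel's theorem in $(t,s)$ now bounds \eqref{bil} by $C(c_1-c_2)^{-1/2}\|G(0)\|_2\|G'(0)\|_2$.

For b), let $f,f'$ be scalar components of one branch of $G$ and one branch of $G'$. Then $(\partial_t+i\sigma\Lambda)f$ and $(\partial_t+i\sigma'\Lambda)f'$ are bounded in $L^2(Q)$ for some $\sigma,\sigma'\in\{0,\pm1\}$. By density it suffices to show $\int\langle\varphi f,f'\rangle dt\to0$ for $\varphi\in C_c^\infty(Q)$. If $\sigma=\sigma'$, the Fourier supports lie in disjoint closed cones, and the commutation lemma gives the claim. If $\sigma\ne\sigma'$, we use that
\[
\varphi(1+\Lambda)^{-1},\qquad\varphi\Lambda(1+\Lambda)^{-1}-\varphi,\qquad\Lambda\varphi(1+\Lambda)^{-1}-\varphi
\]
are compact on $L^2$. Hence $\frac d{dt}\langle\varphi(1+\Lambda)^{-1}f,f'\rangle-i(\sigma'-\sigma)\langle\varphi f,f'\rangle\to0$ in $L^1(0,T)$, and we integrate in time.
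\end{proof}

\section{Existence of a solution up to a defect measure}
We begin with the notions of solution.

\begin{Definition}
A \emph{Leray solution} on $[0,T]$ is a distributional solution of \eqref{NSM} with
\[
u\in C_w([0,T];L^2)\cap L^2H^\alpha,\qquad F\in C([0,T];L^2),\qquad j\in L^2(Q),
\]
which satisfies \eqref{energy} with ``$\le$'' for every $t$. A distributional solution is \emph{regular} if $(u,F)\in C([0,T];L^2)$ and $u\in L^2H^2$.
\end{Definition}

In sections 4 and 5 we study a sequence with the following properties.
\begin{itemize}
\item[{[A1]}] $(u_n,F_n)$ is a regular solution of \eqref{NSM} with force $g_n$ and with $A$ replaced by $A+\mu_n\Delta^2$, where $0\le\mu_n\to0$.
\item[{[A2]}] $(u_n,F_n)(0)\to(u_0,F_0)$ in $L^2$.
\item[{[A3]}] $g_n\to g$ in $L^2H^{-\alpha}$.
\end{itemize}

\begin{Proposition}\label{prop:approx}
Regular solutions with $A+\mu\Delta^2$, $\mu\ge0$, in place of $A$ satisfy the corresponding identity \eqref{energy}. If $\mu>0$, there is a unique regular solution on $[0,T]$ for all $g\in L^2H^{-\alpha}$ and all $u_0,F_0\in L^2$ with $\Div u_0=\Div B_0=0$.
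\end{Proposition}
\begin{proof}
Let $\mathcal X_\tau$ be the space of pairs with the stated regularity on $[0,\tau]$. Agmon's inequality gives $\|u\|_{L^2(0,\tau;L^\infty)}\le C\tau^{1/8}\|(u,F)\|_{\mathcal X_\tau}$. Hence $j$ and $u\otimes u$ belong to $L^2L^2$, and $j\times B\in L^2L^1\subset L^2H^{-2}$. We may therefore test the fluid equation with $u$. Together with \eqref{poy} this gives the energy identity.

For $\mu>0$ the linear equations map sources in $L^2H^{-2}\times L^1L^2$ to $\mathcal X_\tau$. By the same bounds, the solution map is a contraction on a ball of $\mathcal X_\tau$, where $\tau$ depends only on the parameters and on the norms of the data and the force. The energy identity and Gronwall's Lemma allow us to continue up to $T$.
\end{proof}

Under [A1]--[A3], the energy identity gives
\begin{equation}\label{bounds}
\|(u_n,F_n)\|_{L^\infty L^2}+\|u_n\|_{L^2H^\alpha}+\sqrt{\mu_n}\|\Delta u_n\|_Q+\|j_n\|_Q\le C,
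\end{equation}
and the time derivatives are bounded in $L^2H^{-3}$. From now on we pass to subsequences without relabelling. By the Arzel\`a--Ascoli and Aubin--Lions theorems,
\begin{itemize}
\item[a)] $(u_n,F_n)(t)\rightharpoonup(u,F)(t)$ in $L^2$ for every $t$, and the limit is weakly continuous,
\item[b)] $u_n\to u$ weakly in $L^2H^\alpha$ and strongly in $L^2(0,T;L^2_{\rm loc})$,
\item[c)] $j_n\rightharpoonup j$ in $L^2(Q)$.
\end{itemize}
Ohm's law, Maxwell's equations and the energy inequality pass to the limit, and Duhamel's formula gives $F\in C([0,T];L^2)$. Only the limit of $j_n\times B_n$ has to be identified.

Put $\widetilde F_n=F_n-F$. Since $\Pi_a$ commutes with $M$, the identity \eqref{poy} applies to $\Pi_a\widetilde F_n$ as well as to $F_n$. So the left hand sides below are equicontinuous in $t$, and we may assume that
\begin{equation}\label{meas}
\int\varphi|F_n(t)|^2dx\to\int\varphi\,d\varrho_t,\qquad\int\varphi|\Pi_a\widetilde F_n(t)|^2dx\to\int\varphi(x)a(\omega)^2\,dm_t
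\end{equation}
uniformly in $t$, for all $\varphi\in C_0(\R^3)$ and $a\in C^\infty(\Sp)$. Here $\varrho_t$ and $m_t$ are positive measures of bounded mass on $\R^3$ and $\R^3\times\Sp$. They are weak$^*$ continuous in $t$, and $m_0=0$.

The form of the second limit comes from the theorem of Tartar and G\'erard \cite{Ta,Ge}, applied at fixed $t$. It states that a weakly null sequence $V_n$ in $L^2$ has a subsequence and a nonnegative matrix-valued measure $\mathsf H$ on $\R^3\times\Sp$ with $\langle\varphi\,\mathsf p(D)V_n,V_n\rangle\to\int\varphi\operatorname{tr}(\mathsf p\,d\mathsf H)$ for all continuous matrix symbols $\mathsf p$ of degree zero. We write $m=m_t\,dt$.

\begin{Lemma}\label{lem:transport}
There is $\mathbf h\in L^2(m)^3$ such that, with $h=\omega\cdot\mathbf h$,
\begin{equation}\label{h}
\int_Q\varphi\,(j_n,0)\cdot\Pi_a\widetilde F_n\to\int\varphi\,a\,h\,dm\qquad(\varphi\in C_c(Q)),
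\end{equation}
and $\partial_tm+\omega\cdot\nabla m=-2hm$. Moreover, $j_n\times B_n\to j\times B+\mathfrak f$ in distributions, where $\mathfrak f$ is the image of $\mathbf hm$ under $(t,x,\omega)\mapsto(t,x)$.
\end{Lemma}
\begin{proof}
For a finite sum $\Phi=\sum_l\varphi_l(t,x)a_l(\omega)$, Proposition \ref{prop:mult} and \eqref{meas} give $\|\sum_l\varphi_l\Pi_{a_l}\widetilde F_n\|_Q\to\|\Phi\|_{L^2(m)}$. Along a subsequence, $\sum_l\int_Q\varphi_l\,j_n\times\widetilde B_n^{a_l}$ therefore converges to a functional of $\Phi$ that is bounded on $L^2(m)$. We write it as $\int\Phi\,\mathbf h\,dm$. Proposition \ref{prop:mult} iii) gives \eqref{h}. Since $\widetilde B_n^1=\widetilde B_n$, the choice $a=1$ gives the last claim.

Now test \eqref{poy} for $G=\Pi_a\widetilde F_n$ and $J=-\Pi_a(j_n-j,0)$ with $\varphi\in C_c^\infty(Q)$. By Proposition \ref{prop:mult} ii), iv) and \eqref{h}, the limit is $\int(\partial_t\varphi+\omega\cdot\nabla\varphi-2h\varphi)a^2\,dm=0$. Every smooth function of $\omega$ is a difference of squares, so the transport equation follows.
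\end{proof}

A \emph{ray} is a point $\gamma=(y,\omega)\in\R^3\times\Sp\subset\R^6$, and we write $\gamma(t)=y+t\omega$. We also regard functions of $(t,x,\omega)$ as functions of $(t,\gamma)$, through $x=\gamma(t)$. Let $\bar m_t$ be $m_t$ in these coordinates, and put $\pi=\int_0^T\bar m_t\,dt$. We can now carry out the rescaling.

\begin{Proposition}\label{prop:rescale}
We have $\bar m_t\,dt=\mathcal E(t,\gamma)\,dt\,d\pi$ for a function $\mathcal E\ge0$. Set $\mathbf h=0$ where $\mathcal E=0$. Then $\int_0^T|h(t,\gamma)|\,dt=\infty$ for $\pi$-almost every $\gamma$.
\end{Proposition}
\begin{proof}
The transport equation and $m_0=0$ give $\bar m_t=-2\int_0^th\,\bar m_s\,ds$. A $\pi$-null set is $\bar m_s$-null for almost every $s$, and hence for every $s$. So the density $\mathcal E$ exists. For $\pi$-almost every $\gamma$ it satisfies $h\mathcal E\in L^1(0,T)$ and
\[
\mathcal E(t,\gamma)=-2\int_0^th\,\mathcal E\,ds,\qquad\int_0^T\mathcal E(t,\gamma)\,dt=1.
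\]
If $h(\cdot,\gamma)$ were integrable, the rescaled density $\mathcal E(t,\gamma)\exp(2\int_0^th\,ds)$ would be constant. It would then vanish identically, which contradicts the second identity.
\end{proof}

\section{Existence of a Leray solution}
Our aim is to show $\pi=0$. The first tool is a local energy inequality in the spirit of \cite{CKN}, for the high frequencies of the velocity. Until the end of Lemma \ref{lem:lei} we drop the index $n$. All constants are independent of it.

To control the convection term we discard a small set of times. Put
\[
H=1+\|\nabla u\|_2^2+\|j\|_2^2+\|g\|_{H^{-\alpha}}^2,\qquad\eta_r(t)=\theta\Big(r^{-7/4}\int_0^Te^{-|t-s|/r^2}H(s)\,ds\Big).
\]
Then $|\eta_r'|\le Cr^{-2}$. By Chebyshev's inequality, $|\{\eta_r\ne1\}|\le Cr^{1/4}$.

\begin{Lemma}\label{lem:lei}
Let $0<r\le R\le1$, $w=(1-S_r)u$ and $g^r=\Lambda^{-\alpha}\PP(1-S_r)g$. Let $\zeta(t,\cdot)$ be cut-offs at scale $R$ that are absolutely continuous in $t$, with $|\partial_t\zeta|\le c_0r^{-2}+r^{-1/2}\beta(t)$ and $\|\beta\|_{L^2(0,T)}\le c_0$. Assume that $t\ge r^2$, $\eta_r(t)\ne0$ and $\phi_R*|F|^2\le\lambda$ wherever $\zeta\ne0$. Then
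\[
\int_Q\zeta|j|^2\le\int_Q\zeta|E+S_ru\times B|^2+C\int_Q\zeta|g^r|^2+C\mathcal R,
\]
where $\mathcal R=r^{\eps/2}+\big(\sqrt{\lambda/r}+\sqrt\mu/R\big)\|\nabla w\|_Q+R^{-1}\|\Lambda^{\alpha-1}w\|_Q$.
\end{Lemma}
\begin{proof}
We apply $\PP(1-S_r)$ to the fluid equation and test with $\zeta w$. This is allowed, because $w\in L^2H^2$, $\partial_tw\in L^2H^{-2}$ and $\partial_t\zeta\in L^1L^\infty$. With $q$ from Lemma \ref{lem:loc} we obtain
\begin{align}
\frac12\frac d{dt}\int\zeta|w|^2&+\big\langle(A+\mu\Delta^2)w-\Lambda^\alpha g^r,\zeta w\big\rangle+\int\zeta\,j\cdot(w\times B)\notag\\
&=\frac12\int\partial_t\zeta\,|w|^2-\int(j\times B)\cdot q-\int(u\cdot\nabla u)\cdot(\zeta w-q).\label{lei}
\end{align}
By Ohm's law, $w\times B=j-(E+S_ru\times B)$.

First we use \eqref{lei} with $1$ in place of $\zeta$, so that $q=S_rw$. Bernstein's inequality gives $\|S_ru\|_\infty+\|q\|_\infty\le Cr^{-1/2}\|\nabla u\|_2$. With Lemma \ref{lem:loc} c) and \eqref{bounds} we get $\frac d{dt}\|w\|_2^2\le Cr^{-1/2}H$. We also have $\|w\|_2^2\le r^2H$. If $t\ge r^2$ and $\eta_r(t)\ne0$, then $\int_{t-r^2}^tH\le Cr^{7/4}$, and averaging over the starting time gives
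\[
\|w(t)\|_2^2\le(1+Cr^{-1/2})\int_{t-r^2}^tH\,ds\le Cr^{5/4}.
\]

Now we integrate \eqref{lei} over $[0,T]$ with the given $\zeta$. The first term is nonnegative, since $\zeta(0)=0$. The third is at least $\frac12\int_Q\zeta(|j|^2-|E+S_ru\times B|^2)$. In the second we commute $\zeta$ with $\Lambda$, $\Lambda^\alpha$ and $\Lambda^2$. Lemma \ref{lem:loc} a), Young's inequality and \eqref{bounds} give the lower bound
\[
-\frac1{4\nu}\int_Q\zeta|g^r|^2-CR^{-1}\big(\|\Lambda^{\alpha-1}w\|_Q+\sqrt\mu\|\nabla w\|_Q\big).
\]
On the right, the first term is at most $C(r^{4\eps}+r^{1/2})$, because $\|w\|_Q\le Cr^\alpha$. The second is at most $C\sqrt{\lambda/r}\,\|\nabla w\|_Q$ by Lemma \ref{lem:loc} b). The third is at most $Cr^{1/8}$ by Lemma \ref{lem:loc} c) and the bound for $\|w(t)\|_2$.
\end{proof}

We return to the sequence and its limit. Choose $b_l\in C_c^\infty(Q)^3$ with $\|u-b_l\|_{L^2H^\alpha}\le2^{-l}$ and define the Borel functions
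\[
U=|b_1|+\sum_{l\ge1}|b_{l+1}-b_l|,\qquad W(t,x)=(\Gamma*\varrho_t)(x).
\]
The function $U$ is a majorant of $|u|$ that is defined at every point. The next result is the main estimate. It says that the limit velocity controls the growth rate in each direction separately, although $u_n-u$ may be unbounded where the field concentrates.

\begin{Proposition}\label{prop:rate}
We have $|h|\le3(2+U)$ $m$-almost everywhere on $\{W<\infty\}$.
\end{Proposition}
\begin{proof}
Fix a cap pair $a,\tilde a$, a number $L\ge1$, a field $b\in C_c^\infty(Q)^3$ and $\varphi\in C_c^\infty(Q;[0,1])$. Put
\[
\Xi_\infty=\varphi\,\theta(W/L),\qquad X^2=\int\Xi_\infty\tilde a^2\,dm,\qquad X_b^2=\int\Xi_\infty(1+|b|)^2\tilde a^2\,dm .
\]
In Steps 1--5 we prove, with $C$ independent of $\varphi$ and $b$, that
\begin{equation}\label{goal}
\Big|\int\Xi_\infty\,a\,h\,dm\Big|\le3XX_b+C\sqrt L\,\|u-b\|_{L^2H^\alpha}.
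\end{equation}
We write $\Lim=\limsup_{K\to\infty}\limsup_{n\to\infty}$, and $o(1)$ for quantities whose modulus has $\Lim$ zero. Constants in these quantities may depend on the objects just fixed, but never on $n$, $K$ or $k$.

\emph{Step 1: A partition of unity.} Put $G=\Pi_a\widetilde F_n$, $\widetilde G=\Pi_{\tilde a}\widetilde F_n$ and $G'=\widetilde F_n-\widetilde G$, so that $F_n=F+\widetilde G+G'$. Let $\Xi=\varphi\,\theta(L^{-1}\Gamma_K*|F_n|^2)$. As $n\to\infty$, this function converges uniformly to $\varphi\,\theta(L^{-1}\Gamma_K*\varrho_t)\in C_c(Q)$, which tends pointwise to $\Xi_\infty$ as $K\to\infty$. By \eqref{h}, the left hand side of \eqref{goal} equals $\Lim|\int_Q\Xi\,(j_n,0)\cdot G|$. By \eqref{meas},
\begin{equation}\label{X}
\Lim\|\sqrt\Xi\,G\|_Q\le X,\qquad\Lim\|\sqrt\Xi\,(1+|b|)\widetilde G\|_Q=X_b .
\end{equation}
For $k\ge K$ let $R_k=2^{-k}$. Set $r_K=R_K$ and $r_k=R_k^{1+\eps}$ for $k>K$. Define
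\begin{gather*}
\chi_k=\theta\big(R_k^{2\eps-1}\phi_{R_k}*|F_n|^2\big),\qquad\psi_k=1-\theta\big(R_k^{\eps-1}\phi_{R_k}*|G|^2\big),\\
p_k=\prod_{K\le i<k}\chi_i\quad(K\le k\le\infty),\qquad\zeta_k=\Xi\,p_k(1-\chi_k)\psi_k\,\eta_{r_k}.
\end{gather*}
The factor $p_k(1-\chi_k)$ selects the points where $R_k$ is the first scale at which the field is concentrated. The factor $\psi_k$ asks that $G$ takes part in this concentration. Since $p_\infty+\sum_kp_k(1-\chi_k)=1$, we have
\[
\Xi=\Xi p_\infty+\zeta+\zeta',\qquad\zeta=\sum_{k\ge K}\zeta_k,\qquad\zeta'=\Xi\sum_{k\ge K}p_k(1-\chi_k)(1-\psi_k\eta_{r_k}).
\]

\emph{Step 2: Separation of directions.} We claim that
\begin{equation}\label{sep}
\int_Q\zeta'|G|^2+\int_Q\zeta|G'|^2+\int_Q\zeta|F|^2=o(1).
\end{equation}
Fix $t$ and a grid of side $R_k$. Since $\int\phi_{R_k}*|F_n|^2dx\le CR_k^3$, at most $CR_k^{2\eps-1}$ cubes meet $\{\chi_k\ne1\}$. On a cube that meets $\{\psi_k\ne1\}$, the integral of $|G|^2$ is at most $CR_k^{1-\eps}$. Thus $\int_Q(1-\chi_k)(1-\psi_k)|G|^2\le CR_k^\eps$. Moreover, $\int_Q(1-\eta_{r_k})|G|^2\le CR_k^{1/4}$. Summation over $k\ge K$ bounds the first term.

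Next, $\psi_k\le R_k^{\eps-1}\phi_{R_k}*|G|^2$. So Lemma \ref{lem:bil} a) gives $\int_Q\psi_k|G'|^2\le CR_k^\eps$, which bounds the second term. The same inequality gives $\int_Q\zeta\le CR_K^2$. As $\zeta\le1$ and $|F|^2$ is a fixed integrable function, the third term is $o(1)$.

\emph{Step 3: The velocity above the stopping scale.} Put $j^b=E_n+b\times B_n$ and
\[
Y=\ind_{\{\Xi\ne0\}}|S_{r_K}u_n-b|\,|B_n|+\sum_{k\ge K}\ind_{\{\chi_k\ne0\}}|(S_{r_{k+1}}-S_{r_k})u_n|\,|B_n| .
\]
For almost every $t$ we have $u_n(t)\in H^2$, so $S_ru_n(t)\to u_n(t)$ uniformly as $r\to0$. Telescoping gives
\begin{equation}\label{tel}
|E_n+S_{r_k}u_n\times B_n-j^b|\le Y\ \text{ if }\Xi p_k\ne0,\qquad|j_n-j^b|\le Y\ \text{ if }\Xi p_\infty\ne0 .
\end{equation}
By Lemma \ref{lem:trace} b) and \eqref{kappa}, the $k$-th term of the sum in $Y$ has squared $L^2(Q)$-norm at most $CR_k^{1-2\eps}R_k^{-d-\eps}=CR_k^\eps$. In the first term of $Y$ we write
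\[
S_{r_K}u_n-b=S_{r_K}(u_n-u)+S_{r_K}(u-b)+(S_{r_K}b-b).
\]
For fixed $K$ the first summand is bounded, and for each $t$ it tends to zero locally uniformly as $n\to\infty$. The third tends to zero uniformly as $K\to\infty$. To the second we apply Lemma \ref{lem:trace} a). Hence
\begin{equation}\label{Y}
\Lim\|Y\|_Q\le C\sqrt L\,\|u-b\|_{L^2H^\alpha}.
\end{equation}

\emph{Step 4: The current at the stopping scale.} We apply Lemma \ref{lem:lei} to $\zeta_k$, with $R=R_k$ and $r=r_k$. The bounds for the derivatives follow from Lemma \ref{lem:poy} and the product rule, since the sums $\sum_{i\le k}R_i^{-1}$ and $\sum_{i\le k}R_i^{-1/2}$ are geometric. For large $K$, the function $\varphi$ vanishes for $t\le r_K^2$.

If $k>K$, then $\zeta_k$ contains the factor $\chi_{k-1}$, so we may take $\lambda=CR_k^{1-2\eps}$. By \eqref{bounds},
\[
\mathcal R_k\le C\big(r_k^{\eps/2}+(\lambda r_k^{-d})^{1/2}+r_k/R_k\big)\le CR_k^{\eps/2}.
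\]
If $k=K$, the factor $\Xi$ allows $\lambda=2LR_K^d$. Then
\[
\mathcal R_K\le R_K^{\eps/2}+C\beta_{n,K}+C2^K\sqrt{\mu_n},\qquad\beta_{n,K}=2^{K(\alpha-1)}\|\nabla(1-S_{2^{-K}})u_n\|_Q .
\]
Plancherel's theorem and $\alpha>1$ give $\sum_K\beta_{n,K}^2\le C$. We may assume that $\lim_n\beta_{n,K}$ exists for every $K$. By Fatou's Lemma these limits are square summable. Hence $\sum_{k\ge K}\mathcal R_k=o(1)$.

For the force, note that $g_n^{r_k}=(1-S_{r_k})g_n^{2r_K}$. The Hardy--Littlewood maximal theorem and [A3] give $\sum_k\int_Q\zeta_k|g_n^{r_k}|^2\le C\|g_n^{2r_K}\|_Q^2=o(1)$. Summing over $k$ and using \eqref{tel}, we arrive at
\[
\|\sqrt\zeta\,j_n\|_Q\le\|\sqrt\zeta\,j^b\|_Q+\|Y\|_Q+o(1).
\]
Since $|j^b|\le(1+|b|)|F+\widetilde G+G'|$, the estimates \eqref{X} and \eqref{sep} yield $\Lim\|\sqrt\zeta\,j^b\|_Q\le X_b$. Therefore
\begin{equation}\label{cur}
\Lim\|\sqrt\zeta\,(j_n-j^b)\|_Q\le2X_b+\Lim\|Y\|_Q .
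\end{equation}

\emph{Step 5: Proof of \eqref{goal}.} The field $(j^b,0)$ is a fixed smooth matrix of norm at most $1+|b|$ applied to $F+\widetilde G+G'$. In $\int_Q\Xi\,(j^b,0)\cdot G$, the contribution of $F$ vanishes as $n\to\infty$ by weak convergence. That of $G'$ vanishes by Lemma \ref{lem:bil} b). By \eqref{X}, that of $\widetilde G$ has $\Lim$ at most $XX_b$.

In $\int_Q\Xi|j_n-j^b||G|$ we insert $\Xi=\Xi p_\infty+\zeta+\zeta'$ and use \eqref{tel}, \eqref{cur} and \eqref{sep}, respectively. This gives
\[
\Lim\int_Q\Xi\,|j_n-j^b|\,|G|\le2XX_b+2X\Lim\|Y\|_Q .
\]
Since $X\le C$, the bound \eqref{goal} follows from \eqref{Y}.

\emph{Step 6: Localization.} Let $i\in\mathbb N$ and let $Z\subset\{W\le L,\ i-1\le U<i\}$ be a Borel subset of $Q$. In \eqref{goal} we take $b=b_l$, let $\varphi\to\ind_Z$ in $L^1((1+|h|)m)$, and then let $l\to\infty$. Note that $|b_l|\le U$. Finally, we let $a$ and $\tilde a$ converge pointwise to the indicator of a cap $\mathcal C=\{\omega\cdot e\ge c\}$ with $0<c<1$. We obtain
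\[
\Big|\int_{Z\times\mathcal C}h\,dm\Big|\le3(1+i)\,m(Z\times\mathcal C).
\]
By differentiation of measures on $\Sp$, this holds for all Borel sets $\mathcal C$. It then extends from products to all Borel subsets of $\{W\le L,\ i-1\le U<i\}\times\Sp$. So $|h|\le3(1+i)\le3(2+U)$ almost everywhere on this set. As $i$ and $L$ are arbitrary, the Proposition follows.
\end{proof}

Next, the momentum balance shows that a nonzero defect occupies a thick set of rays.

\begin{Proposition}\label{prop:thick}
If $\pi\ne0$, there is a Borel set $\mathcal A$ of rays with $\pi(\mathcal A)>0$ and
\begin{equation}\label{thick}
\int_{\mathcal A}\int_{\mathcal A}\kappa(|\gamma-\gamma'|)\,d\pi(\gamma)\,d\pi(\gamma')<\infty .
\end{equation}
\end{Proposition}
\begin{proof}
If $\sup_{\rho>0}\pi(B(\gamma,\rho))/\rho$ is finite on a set of positive measure, then it is bounded on such a set $\mathcal A$, and \eqref{thick} follows from $d<1$. Otherwise the upper one-dimensional density of $\pi$ is infinite almost everywhere. The set where a finite measure has infinite upper density is $\mathcal H^1$-null \cite[Theorem 6.9]{Mat}. So we may assume that $\pi$ is carried by a $\sigma$-compact set $\mathcal B$ with $\mathcal H^1(\mathcal B)=0$.

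We first show that the forces exerted by different rays cannot cancel. Fix $\gamma=(y,\omega)$. Another ray $(y',\omega')$ can meet $\gamma$ only if $\omega'\ne\omega$, and only at the time $-(y-y')\cdot(\omega-\omega')/|\omega-\omega'|^2$. This is a locally Lipschitz function of $(y',\omega')$. Hence $\gamma$ meets the other rays of $\mathcal B$ at a null set of times. By Fubini's theorem, the map $\iota(t,\gamma)=(t,\gamma(t))$ is injective on a Borel set of full $dt\,d\pi$-measure. It follows that $|\mathfrak f|$ is the image of $|\mathbf h|\mathcal E\,dt\,d\pi$ under $\iota$. The time slices of $\iota((0,T)\times\mathcal B)$ are Lebesgue null, so $\mathfrak f$ is singular.

Thus the finite measure $\mathfrak m=\mathfrak f+(j\times B-u\cdot\nabla u)\,dx\,dt$ on $Q$ satisfies $|\mathfrak m|\ge|\mathfrak f|$. For solenoidal $X\in C_c^\infty(Q)^3$, the limit of the fluid equation reads
\[
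\int X\cdot d\mathfrak m=\int_0^T\langle Au-g,X\rangle-\langle u,\partial_tX\rangle\,dt .
\]
The right hand side is bounded by $C\|X\|_{H^\alpha(\R^4)}$. So Lemma \ref{lem:sol} applies to $\eta(t)\mathfrak m$ for every $\eta\in C_c^\infty(0,T)$.

By Proposition \ref{prop:rescale}, $|\mathbf h|\mathcal E$ does not vanish almost everywhere. We intersect a set $\{|\mathbf h|\mathcal E\ge c\}$, $c>0$, with the preimage under $\iota$ of a suitable set from Lemma \ref{lem:sol}. This gives a set $\mathcal Z$ of positive $dt\,d\pi$-measure with
\begin{equation}\label{4d}
\int_{\mathcal Z}\int_{\mathcal Z}|\iota(t,\gamma)-\iota(t',\gamma')|^{-1-d}\,dt\,d\pi(\gamma)\,dt'\,d\pi(\gamma')<\infty .
\end{equation}
By Lebesgue's density theorem, there are an interval $I$ with rational endpoints and a set $\mathcal A$ with $\pi(\mathcal A)>0$ such that the section $\mathcal Z_\gamma$ fills at least nine tenths of $I$ for every $\gamma\in\mathcal A$. Let $\gamma,\gamma'\in\mathcal A$ and $0<\tau\le|I|/10$. The set of $t\in\mathcal Z_\gamma$ with $t+\tau\in\mathcal Z_{\gamma'}$ has measure at least $|I|/2$, and $|\iota(t,\gamma)-\iota(t+\tau,\gamma')|\le C(\tau+|\gamma-\gamma'|)$. So \eqref{4d} implies
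\[
\int_{\mathcal A}\int_{\mathcal A}\int_0^{|I|/10}(\tau+|\gamma-\gamma'|)^{-1-d}\,d\tau\,d\pi\,d\pi<\infty,
\]
which gives \eqref{thick}.
\end{proof}

We can now prove that the Lorentz force is weakly stable.

\begin{Theorem}\label{thm:stab}
Let $1<\alpha\le\frac32$ and assume {\rm[A1]--[A3]}. Then a subsequence of $(u_n,F_n)$ converges weakly in $L^2$, at every time, to a Leray solution $(u,F)$ of \eqref{NSM}. Moreover, $B_n(t)\to B(t)$ in $L^2_{\rm loc}$ for every $t$, and $j_n\times B_n\to j\times B$ in distributions.
\end{Theorem}
\begin{proof}
Suppose that $\pi\ne0$. Take $\mathcal A$ from Proposition \ref{prop:thick}, and let $\sigma_t$ be the image of $\ind_{\mathcal A}\pi$ under $\gamma\mapsto\gamma(t)$. We average over $t$, as in Kaufman's proof of Marstrand's projection theorem \cite[Chapter 9]{Mat}. If $|y-y'|\ge2T|\omega-\omega'|$, then $|\gamma(t)-\gamma'(t)|\ge c|\gamma-\gamma'|$ on $[0,T]$. Otherwise $|\gamma(t)-\gamma'(t)|\ge c|\gamma-\gamma'||t-t_0|$, where $t_0$ is the time of closest approach. In both cases \eqref{kappa} gives
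\begin{equation}\label{mar}
\int_0^T\Gamma(\gamma(t)-\gamma'(t))\,dt\le C\kappa(|\gamma-\gamma'|).
\end{equation}
Hence $I(t)=\int\Gamma*\sigma_t\,d\sigma_t$ is integrable. By Lemma \ref{lem:trace} c),
\begin{equation}\label{Uint}
\int_{\mathcal A}\int_0^TU(t,\gamma(t))\,dt\,d\pi\le C\|I\|_{L^1}^{1/2}\Big(\|b_1\|_{L^2H^\alpha}+\sum_l\|b_{l+1}-b_l\|_{L^2H^\alpha}\Big)<\infty .
\end{equation}

Next, fix $t$ with $I(t)<\infty$ and consider the closed set $Z=\{\Gamma*\sigma_t\le L\}$, with $L$ so large that $Z\ne\emptyset$. If $\bar x\in Z$ is nearest to $x\in\R^3$, then $|\bar x-y|\le2|x-y|$ for $y\in Z$, and so $\Gamma(x-y)\le16\,\Gamma(\bar x-y)$. Thus $\Gamma*(\ind_Z\sigma_t)\le16L$ everywhere, and $\int_ZW\,d\sigma_t\le16L\varrho_t(\R^3)$. Letting $L\to\infty$, we see that $W(t,\cdot)$ is finite $\sigma_t$-almost everywhere.

Proposition \ref{prop:rate} and \eqref{Uint} now show that $h(\cdot,\gamma)$ is integrable for almost every $\gamma\in\mathcal A$. This contradicts Proposition \ref{prop:rescale}. Hence $\pi=0$, and by continuity $m_t=0$ for all $t$. The claims follow from \eqref{meas} with $a=1$ and from Lemma \ref{lem:transport}.
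\end{proof}

The main result of this article follows.

\begin{Theorem}\label{thm:ex}
Let $\alpha>1$, $\nu>0$ and $\nu_0\ge0$. Let $u_0,E_0,B_0\in L^2(\R^3)^3$ with $\Div u_0=\Div B_0=0$, and let $g\in L^2_{\rm loc}([0,\infty);H^{-\alpha})$. Then \eqref{NSM} has a solution on $[0,\infty)$ that is a Leray solution on every interval $[0,T]$.
\end{Theorem}
\begin{proof}
Let $\alpha\le\frac32$. Proposition \ref{prop:approx} with $\mu_n=1/n$ gives global solutions that satisfy [A1]--[A3] for every $T$. We apply Theorem \ref{thm:stab} for $T=1,2,\dots$ and take a diagonal sequence. If $\alpha>\frac32$, then $\|u\|_\infty\le C\|u\|_2^{1-3/(2\alpha)}\|u\|_{H^\alpha}^{3/(2\alpha)}$ and $L^1\subset H^{-\alpha}$. So the proof of Proposition \ref{prop:approx} applies with $\mu=0$ and with $H^\alpha$ in place of $H^2$.
\end{proof}

\section{Failure of stability for the Newtonian system}
In this section $A=-\nu\Delta$ and $T=1$. We construct a family of rays whose time slices have very small capacity near $t=0$, but not later. Amplifying a wave along these rays then costs little viscous energy, while its Lorentz force stays in $L^2H^{-1}$. Wave packets amplified in logarithmic velocity cores appear in \cite{Yu}, along a single ray and without a momentum equation.

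We use the Perron tree in the form given by Keich \cite{Ke}, and C\'ordoba's $L^2$ argument \cite{Co}. Let $0<\tau\le\frac12$ and $J\in\mathbb N$. For $\mathsf i\in\{0,1\}^J$ put
\[
\ell_{\mathsf i}(t)=\sum_{k=1}^J\mathsf i_k2^{-k}\Big(t-\frac{k\tau}J\Big),\qquad p_t(s)=\sum_{\mathsf i}\ind_{\{|s-\ell_{\mathsf i}(t)|\le2^{1-J}\}} .
\]

\begin{Lemma}\label{lem:perron}
With an absolute constant $C$, we have $|\supp p_t|\le C/J$ for $0\le t\le\tau/2$, $\|p_t\|_{L^2(\R)}^2\le C/\tau$ for $t\ge2\tau$, and $\int_0^1\|p_t\|_{L^2(\R)}^2\,dt\le CJ$.
\end{Lemma}
\begin{proof}
Let $t\le\tau/2$ and $i=\lfloor tJ/\tau\rfloor\le J/2$. The sum of the first $i$ terms of $\ell_{\mathsf i}(t)$ takes at most $2^i$ values, and the rest has modulus at most $2^{1-i}/J$. So $|\supp p_t|\le4/J+2^{2-J/2}$.

For $t\ge2\tau$, the factors $t-k\tau/J$ decrease in $k$ and are at least $\tau$. Looking at the first differing digit, we see that the points $\ell_{\mathsf i}(t)$ are $\tau2^{-J}$-separated. Thus $p_t\le C/\tau$, while $\int p_t=4$.

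Finally, the slopes are distinct multiples of $2^{-J}$. Two strips whose slopes differ by $i2^{-J}$ overlap in an area of at most $C2^{-J}/i$. We sum over all pairs.
\end{proof}

Let $\Omega=\{\omega\in\Sp:\omega\cdot e_2=0,\ \omega\cdot e_3>\frac12\}$. A \emph{beam measure} is a probability measure $\pi=\sum_{l=1}^N\beta_l(y)^2dy\otimes\delta_{\omega_l}$ on rays, with $\beta_l\in C_c^\infty(\R^3)$ and $\omega_l\in\Omega$. For a continuous scalar or vector function $\Phi$ on $[0,1]\times\overline\Omega$ we put
\[
\Phi[\pi](t,x)=\sum_l\Phi(t,\omega_l)\,\beta_l(x-t\omega_l)^2 .
\]
The next Lemma replaces a beam measure by many small Perron trees. Their size is the critical one from the homogenization of perforated domains \cite{CM}.

\begin{Lemma}\label{lem:replace}
Let $\pi$ be a beam measure and $\mathcal O\subset\R^3\times\Omega$ a neighbourhood of its support. Let $c,\eta>0$, let $\tau,J$ be as above, and fix finitely many functions $\Phi$. Then there are a beam measure $\pi'$ supported in $\mathcal O$ and a solenoidal $v\in C_c^\infty([0,\tau/2]\times\R^3)^3$ such that, with an absolute constant $C$,
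\begin{itemize}
\item[i)] $v=e_3$ near $\{(t,\gamma(t)):0\le t\le\tau/2,\ \gamma\in\supp\pi'\}$,
\item[ii)] $\|\nabla v(t)\|_2^2\le Cc/J$ and $\|v(t)\|_2+\|v(t)\|_4+\|\partial_tv(t)\|_{H^{-1}}\le\eta$ for $t\le\tau/2$,
\item[iii)] $\|\Phi[\pi'](t)-\Phi[\pi](t)\|_{H^{-1}}\le Cc^{-1/2}\|p_t\|_{L^2}\sup_\omega|\Phi(t,\omega)|+\eta$ for $t\le1$ and each given $\Phi$.
\end{itemize}
\end{Lemma}
\begin{proof}
\emph{A model velocity.} Use coordinates $(s,x')\in\R\times\R^2$. By Lemma \ref{lem:perron} there is $\chi\in C_c^\infty(\R^2;[0,1])$ with $\chi=1$ near $\{(t,s):0\le t\le\tau/2,\ s\in\supp p_t\}$ and $\int\chi(t,s)\,ds\le C/J$ for $0\le t\le\tau/2$. For small $\delta$ put $L=\log(1/\delta)$ and $\psi(x')=\theta(\log(4\delta)/\log|x'|)$ for $|x'|<1$, extended by zero. Then $\psi=1$ for $|x'|\le4\delta$, $\psi=0$ for $|x'|\ge2\sqrt\delta$, and $|\nabla^i\psi|\le CL^{-1}|x'|^{-i}$ for $i=1,2$.

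Every unit vector $e$ is the curl of a linear field $\mathsf A(x')$ with $|\nabla\mathsf A|\le C$. The field $V=\curl(\chi\psi\mathsf A)$ equals $e$ near $\{s\in\supp p_t,\ |x'|\le2\delta\}$, and $\|\nabla V(t)\|_2^2\le C/(JL)+C_\chi\delta$. We fix $\delta$ so small that $C_\chi\delta\le1/(JL)$.

\emph{The clusters.} Let $\rho$ be small. For the $l$-th beam consider the points $y\in\rho\mathbb Z^3+(l\rho/N)e_2$ with $\beta_l(y)\ne0$. Give them the masses $m_y=\rho^3\beta_l(y)^2/Z_\rho$, where $Z_\rho\to1$ makes the total mass equal to one. Since $\omega_l\cdot e_2=0$, the balls $B_y(t)=B(y+t\omega_l,\rho/(3N))$ are pairwise disjoint for all $t$. Put $D_y=cLm_y=O(\rho^3)$. In $B_y(t)$ we use the coordinates $(s,x')=(x-y-t\omega_l)/D_y$, rotated so that the $s$-axis is tangent to $\Omega$ at $\omega_l$.

We replace $y$ by a cluster of $2^J$ beams of mass $2^{-J}m_y$. The beam with index $\mathsf i$ starts as the square of a rescaled standard bump, supported in $|s-\ell_{\mathsf i}(0)|\le2^{-J}$, $|x'|\le\delta$. Its direction is $\omega_l$ turned within $\Omega$ by the angle $D_y\ell_{\mathsf i}'$ towards the positive $s$-axis. These beams form $\pi'$, which is supported in $\mathcal O$ for small $\rho$. At time $t$, the centre of beam $\mathsf i$ has the coordinates $(\ell_{\mathsf i}(t),0)+O(D_y)$. So for small $\rho$ the spatial density of the cluster satisfies
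\begin{equation}\label{cluster}
\sigma_y(t,x)\le Cm_yD_y^{-3}\,p_t(s)\,\delta^{-2}\ind_{\{|x'|\le2\delta\}} .
\end{equation}

In each ball let $v$ be the field $V(t,s,x')$, with $e$ corresponding to $e_3$, and let $v=0$ elsewhere. Then i) holds, and $\|\nabla v\|_2^2\le C\sum_yD_y/(JL)=Cc/J$. In each ball, $v$ and $(\partial_t+\omega_l\cdot\nabla)v$ are bounded independently of $\rho$. The volume of $\supp v(t)$ tends to zero with $\rho$. This gives ii).

\emph{Proof of iii).} The mean of $|x-\bar x|^{-1}$ over the two discs $|x'|,|\bar x'|\le2\delta$ is at most $C(|s-\bar s|+\delta)^{-1}$. Hence \eqref{cluster} and Young's inequality give
\[
\|\sigma_y(t)\|_{\dot H^{-1}}^2\le Cm_y^2D_y^{-1}L\|p_t\|_{L^2}^2=Cc^{-1}m_y\|p_t\|_{L^2}^2 .
\]
Let $X\in H^1$ and let $X_y$ be its mean on $B_y(t)$. We cut off $X-X_y$ to this ball and use Poincar\'e's inequality. This gives
\[
\sum_y\int|X-X_y|\,\sigma_y\,dx\le C\sum_y\|\sigma_y\|_{\dot H^{-1}}\|\nabla X\|_{L^2(B_y(t))}\le Cc^{-1/2}\|p_t\|_{L^2}\|\nabla X\|_2 .
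\]
So, up to the first term in iii), we may spread each cluster uniformly over its ball. For each $l$, the resulting density is the translate by $t\omega_l$ of a function that is bounded and compactly supported, uniformly in $\rho$. This function converges to $\beta_l^2$ weakly in $L^2$, hence strongly in $H^{-1}$. The directions in the clusters converge to $\omega_l$. Thus iii) holds for small $\rho$.
\end{proof}

\begin{Theorem}\label{thm:counter}
Let $A=-\nu\Delta$. There are smooth solutions $(u_n,F_n)$ of \eqref{NSM} on $[0,1]$ with smooth forces $g_n$, all compactly supported, such that
\[
(u_n,F_n)(0)\to0\text{ in }L^2,\qquad g_n\to g\text{ in }L^2H^{-1},\qquad u_n\to u\text{ in }C([0,1];L^2)\cap L^2H^1,
\]
the currents are bounded in $L^2(Q)$, and $F_n(t)\rightharpoonup0$ for every $t$. Nevertheless $\|B_n(1)\|_2\to1$, and $(u,0)$ is not a distributional solution of \eqref{NSM} with the force $g$.
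\end{Theorem}
\begin{proof}
\emph{Step 1: The amplitudes.} For $k\ge1$ let $\tau_k=8^{-k}$. Choose $\lambda_k\in C_c^\infty(\tau_k/4,\tau_k/2)$ with $0\le\lambda_k\le C16^k$ and $\int\lambda_k=2^k$. For $n\le\infty$ put $\lambda^{(n)}=\sum_{k\le n}\lambda_k$ and
\[
a_n(t,\omega)=\exp\int_t^1\big(1-\lambda^{(n)}(s)\,\omega\cdot e_3\big)ds,\qquad\Phi_n=(1-\lambda^{(n)}\omega\cdot e_3)\,a_n\,\omega .
\]
Since $\lambda_{k-1}$ is supported in $(2\tau_k,4\tau_k)$, we have $a_n\le C\exp(-2^{k-2})$ for $t\le2\tau_k$ and $k\le n+1$. Thus the $\Phi_n$ are uniformly bounded, and
\begin{equation}\label{decay}
|\Phi_n(t,\omega)|\le C\exp(-2^{k-3})\qquad(t\le2\tau_k,\ k\le n+1).
\end{equation}
In particular, $\Phi_\infty$ extends continuously to $t=0$.

\emph{Step 2: The rays and the velocity.} Start with any beam measure $\pi_0$. We obtain $\pi_k$ and $v_k$ from $\pi_{k-1}$ by Lemma \ref{lem:replace}, applied with the functions $\Phi_\infty$ and $1$ and with
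\[
\tau=\tau_k,\qquad c=32^k,\qquad J=2^{12k},\qquad\eta=2^{-k}(1+\|\lambda_k\|_{C^1})^{-1}.
\]
We take $\mathcal O$ inside a fixed bounded set, and so small that property i) for $v_1,\dots,v_{k-1}$ holds for all rays in $\mathcal O$. Then $u_n=\sum_{k\le n}\lambda_kv_k$ equals $\lambda^{(n)}e_3$ along all rays in $\supp\pi_n$, and $u_n(0)=0$.

By ii), $\|\lambda_k\nabla v_k\|_Q^2\le C\,256^k\,8^{-k}\,32^k\,2^{-12k}=C4^{-k}$. With the choice of $\eta$, this shows that $u_n\to u$ in $L^2H^1\cap C([0,1];L^2\cap L^4)$ and $\partial_tu_n\to\partial_tu$ in $L^2H^{-1}$. Hence $\partial_tu_n+u_n\cdot\nabla u_n-\nu\Delta u_n$ converges in $L^2H^{-1}$ to the same expression for $u$.

By iii), Lemma \ref{lem:perron} and \eqref{decay},
\[
\|\Phi_\infty[\pi_k]-\Phi_\infty[\pi_{k-1}]\|_{L^2H^{-1}}^2\le C32^{-k}\big(8^k+2^{12k}\exp(-2^{k-2})\big)+C4^{-k}\le C4^{-k}.
\]
In the same way $\|1[\pi_n]\|_{L^2H^{-1}}\le C16^n$. The difference $\Phi_n-\Phi_\infty$ vanishes for $t\ge2\tau_{n+1}$, so \eqref{decay} gives the pointwise bound $|(\Phi_n-\Phi_\infty)[\pi_n]|\le C\exp(-2^{n-2})\,1[\pi_n]$. Therefore $\Phi_n[\pi_n]$ converges in $L^2H^{-1}$ to some $\mathfrak f$.

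For $t\ge\frac12$ we have $\Phi_n\cdot e_3\ge\frac12$. Testing with a compactly supported solenoidal field that equals $e_3$ on a large ball, we see that $\mathfrak f$ is not a gradient.

\emph{Step 3: The field.} We use geometric optics \cite{La}. Fix $n$ and write $\pi_n=\sum_l\beta_l^2dy\otimes\delta_{\omega_l}$. Put $\mathcal LF=\partial_tF-MF+(E+u_n\times B,0)$ and
\[
\varphi_l=l\,(x\cdot\omega_l-t),\qquad f_l=\sqrt{2a_n(t,\omega_l)}\,\beta_l(x-t\omega_l),\qquad\mathsf F_l=f_l\,(e_2,\omega_l\times e_2).
\]
For large $\varkappa$ let $F^\varkappa$ be the smooth solution of $\mathcal LF=0$ with
\[
E=\sum_lf_l\cos(\varkappa\varphi_l)e_2,\qquad B=\curl\sum_l(\varkappa l)^{-1}f_l\sin(\varkappa\varphi_l)e_2\qquad\text{at }t=0.
\]
By finite speed of propagation, its support lies in a fixed compact set.

On the support of $f_l$ we have $u_n=\lambda^{(n)}e_3$. So the current of $\mathsf F_l$ is $(1-\lambda^{(n)}\omega_l\cdot e_3)f_le_2$, and \eqref{alg} gives
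\[
P_{\omega_l}\mathcal L\mathsf F_l=\big(\partial_t+\omega_l\cdot\nabla+\tfrac12(1-\lambda^{(n)}\omega_l\cdot e_3)\big)\mathsf F_l=0 .
\]
The matrix $P_{\omega_l}-P_{-\omega_l}-I$ annihilates $\mathsf F_l$ and is invertible on the kernel of $P_{\omega_l}$. Hence there is a smooth, compactly supported $\mathsf F_l'$ with $il(P_{\omega_l}-P_{-\omega_l}-I)\mathsf F_l'=-\mathcal L\mathsf F_l$. Then
\[
\mathcal L\big(e^{i\varkappa\varphi_l}(\mathsf F_l+\varkappa^{-1}\mathsf F_l')\big)=\varkappa^{-1}e^{i\varkappa\varphi_l}\mathcal L\mathsf F_l'.
\]
The energy estimates for $\mathcal L$ show that $F^\varkappa-\sum_l\cos(\varkappa\varphi_l)\mathsf F_l$ is $O(\varkappa^{-1})$ in $L^\infty L^2$ and $O(1)$ in $L^\infty H^1$. So it tends to zero in $L^\infty L^4$.

The wave vectors $l\omega_l$ have different lengths, so products of different beams converge weakly to zero. Thus, as $\varkappa\to\infty$, we have $\|B^\varkappa(t)\|_2^2\to\int a_n\,d\pi_n$, and likewise for $E^\varkappa$. Moreover, $j^\varkappa\times B^\varkappa$ is bounded in $L^\infty L^2$ and converges weakly to $\Phi_n[\pi_n]$ at every time, hence strongly in $L^2H^{-1}$. Finally, $F^\varkappa\to0$ in $L^\infty H^{-1}$.

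Let $F_n=F^{\varkappa_n}$, with $\varkappa_n$ so large that the errors in the last two limits, and in the norms at $t=0$ and $t=1$, are at most $1/n$. Then $F_n(0)\to0$, $\|B_n(1)\|_2\to1$ and $j_n\times B_n\to\mathfrak f$ in $L^2H^{-1}$. The pair $(u_n,F_n)$ solves \eqref{NSM} with $p=0$ and
\[
g_n=\partial_tu_n+u_n\cdot\nabla u_n-\nu\Delta u_n-j_n\times B_n\longrightarrow g=\partial_tu+u\cdot\nabla u-\nu\Delta u-\mathfrak f .
\]
By \eqref{energy}, $F_n$ and $j_n$ are bounded, and so $F_n(t)\rightharpoonup0$. The pair $(u,0)$ has no Lorentz force and $\mathfrak f$ is not a gradient. Hence $(u,0)$ does not solve the limit equation.
\end{proof}

\section{Remarks and discussion}
We first compare the results with the literature. As far as we know, Theorem \ref{thm:ex} is the first global existence result for general large data with $1<\alpha<\frac32$, even for smooth data and $g=0$. For $\alpha=\frac32$ it removes the assumption $F_0\in H^s$, $s>0$, from the existence part of \cite[Theorem 1.2]{KLN}. That theorem also gives uniqueness and regularity, which we do not claim. Our range includes $1<\alpha<\frac54$, where the fluid equation alone is supercritical.

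Theorem \ref{thm:stab} is consistent with the example of \cite{Yu} for prescribed velocities in $L^2H^{3/2}$. There the limiting Lorentz force is a Dirac mass moving along one ray. For the coupled system, Lemma \ref{lem:sol} rules out such a force.

Next, we point out where the geometry requires $\alpha>1$, that is $d<1$. In Step 2 of Proposition \ref{prop:rate}, the concentration set must have dimension below one, so that transversal waves cannot share it. In Proposition \ref{prop:thick}, thin families of rays must be $\mathcal H^1$-null, and the solenoidal kernel of Lemma \ref{lem:sol} must be positive in the direction $e$. Finally, \eqref{mar} fails by a logarithm when $d=1$. The Perron trees of section 6 turn this logarithm into a loss of compactness.

Finally, we do not decide whether the Newtonian system has a Leray solution for all data of finite energy. Theorem \ref{thm:counter} uses external forces, and it concerns stability, not existence. It shows that a compactness proof for $\alpha=1$ and $g=0$ must use some property that is lost under forces converging in $L^2H^{-1}$. Leray's argument for the Navier--Stokes equations and the proof given here for $\alpha>1$ both tolerate such forces.

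\begin{thebibliography}{99}\small
\bibitem{AH} D.~R. Adams and L.~I. Hedberg. \emph{Function Spaces and Potential Theory}. Springer, 1996.
\bibitem{AG} D. Ars\'enio and I. Gallagher. Solutions of Navier--Stokes--Maxwell systems in large energy spaces. \emph{Trans. Amer. Math. Soc.} 373, 2020. arXiv:1811.01364.
\bibitem{AHH} D. Ars\'enio, Z. Hassainia and H. Houamed. Axisymmetric incompressible viscous plasmas: global well-posedness and asymptotics. \emph{Forum Math. Sigma} 12, 2024.
\bibitem{AIM} D. Ars\'enio, S. Ibrahim and N. Masmoudi. A derivation of the magnetohydrodynamic system from Navier--Stokes--Maxwell systems. \emph{Arch. Ration. Mech. Anal.} 216, 2015.
\bibitem{AS} D. Ars\'enio and L. Saint-Raymond. \emph{From the Vlasov--Maxwell--Boltzmann System to Incompressible Viscous Electro-magneto-hydrodynamics}. EMS, 2019. arXiv:1604.01547.
\bibitem{BR} V. Barbu and M. R\"ockner. On a random scaled porous media equation. \emph{J. Differential Equations} 251, 2011.
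\bibitem{BHW} Z. Brze\'zniak, F. Hornung and L. Weis. Martingale solutions for the stochastic nonlinear Schr\"odinger equation in the energy space. \emph{Probab. Theory Related Fields} 174, 2019.
\bibitem{CKN} L. Caffarelli, R. Kohn and L. Nirenberg. Partial regularity of suitable weak solutions of the Navier--Stokes equations. \emph{Comm. Pure Appl. Math.} 35, 1982.
\bibitem{CM} D. Cioranescu and F. Murat. Un terme \'etrange venu d'ailleurs. In \emph{Nonlinear Partial Differential Equations and their Applications, Coll\`ege de France Seminar II}. Pitman, 1982.
\bibitem{Co} A. C\'ordoba. The Kakeya maximal function and the spherical summation multipliers. \emph{Amer. J. Math.} 99, 1977.
\bibitem{Ge} P. G\'erard. Microlocal defect measures. \emph{Comm. Partial Differential Equations} 16, 1991.
\bibitem{GIM} P. Germain, S. Ibrahim and N. Masmoudi. Well-posedness of the Navier--Stokes--Maxwell equations. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 144, 2014.
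\bibitem{Ho} L. Hornung. Strong solutions to a nonlinear stochastic Maxwell equation with a retarded material law. arXiv preprint, March 2017.
\bibitem{HIS} H. Houamed, S. Ibrahim and B. Said-Houari. Optimal time-decay of global solutions to the Navier--Stokes--Maxwell system. arXiv:2609.15095, 2026.
\bibitem{IK} S. Ibrahim and S. Keraani. Global small solutions for the Navier--Stokes--Maxwell system. \emph{SIAM J. Math. Anal.} 43, 2011.
\bibitem{JMR} J.-L. Joly, G. M\'etivier and J. Rauch. Global solutions to Maxwell equations in a ferromagnetic medium. \emph{Ann. Henri Poincar\'e} 1, 2000.
\bibitem{KLN} K. Kang, J. Lee and D.~D. Nguyen. Well-posedness, magnetic helicity conservation, inviscid limit and asymptotic stability for the generalized Navier--Stokes--Maxwell equations. arXiv:2401.14839, 2024.
\bibitem{Ke} U. Keich. On $L^p$ bounds for Kakeya maximal functions and the Minkowski dimension in $\R^2$. \emph{Bull. London Math. Soc.} 31, 1999.
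\bibitem{La} P.~D. Lax. Asymptotic solutions of oscillatory initial value problems. \emph{Duke Math. J.} 24, 1957.
\bibitem{Mas} N. Masmoudi. Global well posedness for the Maxwell--Navier--Stokes system in 2D. \emph{J. Math. Pures Appl.} 93, 2010.
\bibitem{Mat} P. Mattila. \emph{Geometry of Sets and Measures in Euclidean Spaces}. Cambridge University Press, 1995.
\bibitem{PV} F. Planchon and L. Vega. Bilinear virial identities and applications. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42, 2009.
\bibitem{Ta} L. Tartar. H-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 115, 1990.
\bibitem{Yu} C. Yu. Spectral compactness and critical Lorentz defects for Maxwell--Ohm evolution with prescribed velocity. arXiv:2609.24962, 2026.
\end{thebibliography}
\end{document}
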